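# The directed landscape and the stationary horizon in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider undirected first-passage percolation on $\mathbb Z^2$ with i.i.d. edge weights that have a log-concave density. This includes exponential weights (the Eden model) and uniform weights. We prove that the rescaled metric converges to the directed landscape in every direction in which the limit shape is curved. In particular, passage times have variance $n^{2/3+o(1)}$ and a GUE Tracy–Widom limit, and Busemann functions converge to the stationary horizon. Curvature is assumed, not proved. Nothing is assumed about exponents, concentration or invariant measures.

## 1. Introduction

### 1.1. First-passage percolation and the directed landscape

The directed landscape (DL) of [DOV] and its marginal, the KPZ fixed point of [MQR], are the expected scaling limits of planar random metrics and of one-dimensional random growth. Convergence is known for solvable models [DOV, DV, ACH] and for certain perturbations of them [DZ].

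First-passage percolation (FPP) is the classical model for which the same limit is conjectured. It has no known formulas and no known invariant measure. Results on its fluctuations usually assume curvature of the limit shape, often together with concentration at the scale of the standard deviation [NP, Ch2, Ga]; see [ADH]. For rotationally invariant models, such concentration was proved in [BSiS].

Strict convexity and differentiability of the limit shape for exponential weights are the subject of the recent preprint [OA]. Variance bounds for rotationally invariant models are studied in [AB]. Unrefereed drafts that propose variance of order $n^{2/3}$ for such models, and uniform curvature on the lattice, are discussed in [X1, X2]. We use none of these results. To our knowledge, none identifies a limit law.

We show that for log-concave weights, curvature alone implies the full scaling limit.

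### 1.2. Busemann functions and the stationary horizon

Busani, Seppäläinen and Sorensen [BSS] proved that the stationary horizon (SH) of [Bu] is the Busemann process of DL. Their first open problem asks for convergence to SH in further models. Theorem 2.3 gives this for FPP.

The proof starts from the stationary profiles. We first show that every subsequential limit preserves Brownian motion, and we then deduce that it is DL.

### 1.3. Two mechanisms

Let two sources compete, and insert a thin strip of fresh edges along the interface between them. This increases their distance. It changes the winning time only if the winner passes close to the interface, and that forces a near tie. The result is a heat equation in the distance and the relative height of the sources. Its coefficient is determined at the point where the two geodesics merge, and a coupling shows that it is constant. This gives Brownian motion.

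The KPZ fixed point is a Fredholm determinant of a Brownian hitting kernel. Invariance of Brownian motion makes the entries of this kernel martingales. A local change of the profile changes the kernel by approximately rank one, so its minors are martingales too. This identifies the transition probabilities.

### 1.4. Inputs

The results we quote are collected in Appendix A. The integrable inputs concern only the limit objects.

Several ideas are borrowed:

- Record scales and the bootstrapping of tails follow [BSiS, GH].
- The proof of Theorem 3.1 includes a block version of the argument of [NP].
- Gu and Quastel [GQ] obtained Brownian invariance for the KPZ equation from a cancellation between two polymer paths. The strip insertion is a geometric relative of that cancellation.
- The coupling in Section 5.3 is in the spirit of [Ke3].
- Lemma 6.2 is a form of the identity in [Ra, EJS].
- Rank-one perturbations were used for TASEP in [NQR1].

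A different uniqueness theory for the stationary KPZ fixed point appears in [GGP].

### 1.5. Organization of the paper

Section 2 states the results. Section 3 constructs nondegenerate subsequential limits, and Section 4 develops local tools for them. Section 5 proves Brownian invariance. Section 6 identifies the limit and proves the main theorems. Section 7 lists open problems.

## 2. Model and main theorems

### 2.1. First-passage percolation

The edges of $\mathbb Z^2$ carry i.i.d. weights with a log-concave density on $[0,\infty)$. Let $T(p,q)$ be the least total weight of a path between the lattice points nearest to $p,q\in\mathbb R^2$. The time constant $\mu(z)=\lim_n T(0,nz)/n$ is a norm. Constants $c,C>0$ may change from line to line.

**Definition 2.1.** A vector $u$ with $\mu(u)=1$ is a *curved direction* if the following hold.

(i) There is $c>0$ such that every direction $u'$ near $u$ has a linear functional $\lambda_{u'}$ with
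$$c|z|\,\angle(z,u')^2\le \mu(z)-\lambda_{u'}(z)\le c^{-1}|z|\,\angle(z,u')^2\qquad(z\in\mathbb R^2).$$

(ii) There is $u^\perp\in\ker\lambda_u$ with $\mu(u+vu^\perp)=1+v^2+o(v^2)$ as $v\to0$.

By convexity, if (i) holds on an arc, then almost every direction in that arc is curved.

### 2.2. Main theorems

Let $\mathcal L$ be the directed landscape, so that $\mathcal L(0,0;0,1)$ has the GUE Tracy–Widom law. For real $n>0$ set
$$\sigma_n^2=\frac{\operatorname{Var}T(0,nu)}{\operatorname{Var}\mathcal L(0,0;0,1)},\qquad (x,s)_n=snu+x\sqrt{n\sigma_n}\,u^\perp .$$

**Theorem 2.2.** *Let $u$ be a curved direction.*

(i) *For every $r>0$, $\sigma_{rn}/\sigma_n\to r^{1/3}$. In particular, $\operatorname{Var}T(0,nu)=n^{2/3+o(1)}$.*

(ii) *In distribution, uniformly on compact subsets of $\{s<t\}$,*
$$\mathcal L_n(x,s;y,t):=\frac{n(t-s)-T\big((x,s)_n,(y,t)_n\big)}{\sigma_n}\Longrightarrow\mathcal L(x,s;y,t).$$

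(iii) *In particular, $(n-T(0,nu))/\sigma_n$ converges to the GUE Tracy–Widom law.*

Let $\{G_\xi\}$ be the stationary horizon, normalized as in [BSS]. Define the rescaled Busemann functions
$$B_n^\xi(x)=\limsup_{t\to\infty}\big[\mathcal L_n(x,0;\xi t,t)-\mathcal L_n(0,0;\xi t,t)\big].$$

**Theorem 2.3.** *Let $u$ be a curved direction and $\xi_1<\dots<\xi_k$. Then $(B_n^{\xi_1},\dots,B_n^{\xi_k})\Rightarrow(G_{\xi_1},\dots,G_{\xi_k})$ uniformly on compact sets. The same holds with $\liminf$ in place of $\limsup$.*

*Remark 2.4.* Every direction is expected to be curved, but we do not prove that any is. We also do not prove that $\sigma_n/n^{1/3}$ converges.

From now on $u$ is a fixed curved direction and $\lambda=\lambda_u$.

## 3. Subsequential limits

### 3.1. Scales and limit fields

Put $X(p,q)=\mu(q-p)-T(p,q)$ and $\varphi(z)=\sup_{m\ge1}m^{-2}\|X(0,z)\|_{L^m}$. By Theorem A.1, $\varphi(z)\le C(1+|z|)^{3/5}$.

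For a *level* $e\in(0,1]$ let $\rho_e=\mu-\lambda+e\mu$. Let $w(e)$ be the least $w\ge1$ such that
$$\varphi(z)\le w^{1/4}(w+\rho_e(z))^{3/4}\quad\text{for all }z.$$
Since $\rho_e\le\rho_{re}\le r\rho_e$ for $r\ge1$,
$$w(re)\le w(e)\le r^3w(re).\tag{3.1}$$
Call $e$ an *$A$-record* if $w(re)\le Ar^{-1/8}w(e)$ for $1\le r\le1/e$.

A *frame* is a triple $(u',e,w)$. In it, the point $(w/e)tu'+(w/\sqrt e)xu'^\perp$ has coordinates $(x,t)$. For $u'\ne u$ we take $u'^\perp$ to be a unit vector in $\ker\lambda_{u'}$. A path from $p$ to $q$ has *weight* $(\lambda_{u'}(q-p)-\text{passage time})/w$, and its *cost* is minus its weight. We write $M(p;q)$ for the maximal weight, and we measure $X$ in units of $w$.

Set $\theta=\rho_e(z)/w$ and $s=e\mu(z)/w$, where $\rho_e$ is formed with $\lambda_{u'}$. If $e$ is an $A$-record, then the frame $(u,e,w(e))$ satisfies
$$\varphi(z)\le C+Cw(1+\theta)^{3/4}(1\wedge s)^{1/32}.\tag{3.2}$$
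For $s\ge1$ this is the definition of $w(e)$. For $s<1$, use the definition at level $e/s$, or Theorem A.1 if $e/s>1$.

Take a sequence of frames satisfying (3.2), with $u'\to u$, $e\to0$ and $ce^{-c}\le w\le Ce^{-C}$. Its *limit field* is the limit of $M$ along a free ultrafilter, defined on the ultraproduct (Loeb) probability space. A path is now a sequence of lattice paths, and its weight is the limit of their weights. We use this space because the edges remain available. Disjoint regions are independent, Fubini's theorem holds, and the inequalities of Theorem A.2 pass to the limit.

A limit field is stationary and has independent time increments. Its law is invariant under $M(p;q)\mapsto M(-q;-p)$. It has the form
$$M(x,s;y,t)=X(x,s;y,t)-(t-s)\Lambda\Big(\frac{y-x}{t-s}\Big),$$
with $\Lambda$ uniformly convex and $\mathbb EX\le0$. When $u'=u$, we have $\Lambda(v)=v^2$. Call the field *standard* if it comes from frames $(u,e,w(e))$.

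**Theorem 3.1.**

(i) *There is $A$ such that every level is an $A$-record.*

(ii) *For $\varepsilon,\tau,b>0$ there is $p>0$ such that, in every standard field, with probability at least $p$ some path from $(0,0)$ to $(0,\tau)$ inside $[-\varepsilon,\varepsilon]\times[0,\tau]$ has weight at least $b$.*

### 3.2. Proofs

**Lemma 3.2.** *In a limit field there is a random $K$, with $\mathbb P(K>k)\le Ce^{-k^c}$, such that for all $p,q$,*
$$|X(p,q)|\le K\log^C(2+|p|+|q|)\,(1+\theta)^{4/5}(1\wedge s)^{1/40}.\tag{3.3}$$
*Here $s$ is the duration and $\theta\asymp s+x^2/s$, where $x$ is the displacement. The bound also holds before the limit, up to $o(1)$.*

*The field is continuous and satisfies the metric composition law. A piece of duration $s$ of a geodesic has weight $O(s^{1/40})$.*

*Proof.* By (3.2), a step of duration $\delta$ and displacement $O(\delta)$ costs $O(\delta^{1/32})$, with stretched exponential tails. Chaining along dyadic grids therefore joins every point, forward and backward, to the grid of mesh $\delta$. The cost is at most $K\log^C(2+|p|)\delta^{1/33}$.

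Given $p,q$, take $\delta$ to be a large power of $(1\wedge s)/(1+\theta)$. The triangle inequality reduces (3.3) to grid points, where it follows from (3.2) and a union bound.

By (3.3), geodesics are confined to bounded sets and are directed in the limit. This gives the composition law.

Let $E(s)$ be the largest value of $x^2/s$ over pieces of duration $s$ of a geodesic. Comparing a piece with its two halves gives
$$\sqrt{E(s/2)}\le\sqrt{E(s)/2}+C\big(Ks^{1/40}(1+E(s)+E(s/2))^{4/5}\big)^{1/2}.$$
Hence $E(s)=O(s^{1/40})$, which proves the last claim. Continuity follows by rerouting short initial and final pieces. ∎

**Lemma 3.3.** *A limit field of frames $(u,e,w(e))$ at $A$-records is not deterministic.*

*Proof.* **Step 1: a deterministic limit field has $X=0$.** Write $M(z)=M(0;z)$. By the universal chord theorem, a geodesic from $0$ to $Nz$ has a piece with increment $z$. Delete this piece and translate the rest. This gives $M(Nz)\le M(z)+M((N-1)z)$. So $X(0,Nz)\le NX(0,z)\le0$, and (3.3) forces $X(0,z)=0$.

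**Step 2: if $X=0$, then $\varphi(z)=o(w)$ for $z$ in compact subsets of $\{t>0\}$.** Since $X(0,z)\to0$ in probability, it suffices to bound both tails by $Ce^{-r^{2/3}}$. The lower tail follows from log-concavity (Theorem A.2).

Suppose $X(0,z)\ge r$. Then $T(0,z)\le\mu(z)$ and $r\le\mu(z)$. By Theorem A.1 and (3.3), outside an event of probability $Ce^{-cr}$, the geodesic lies in $[-r^C,r^C]\times[-C,C]$. With probability at least $1/2$, no path in this region has weight above $\log^Cr$. But the geodesic contains $cr/\log^Cr$ disjoint such paths. The BK inequality gives the bound.

**Step 3.** By minimality of $w$, there is $z$ with $\varphi(z)\ge\frac12w^{1/4}(w+\rho_e(z))^{3/4}$. We must have $e\mu(z)\ge c(w+\rho_e(z))$. Otherwise $\rho_{re}(z)\le2(w+\rho_e(z))$ for some large $r$, and the record property would make $\varphi(z)$ smaller.

Put $N=e\mu(z)/w$. If $N$ stays bounded, Steps 1 and 2 finish the proof.

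If $N\to\infty$, consider the frame $u'=z/\mu(z)$, $w'=N^{3/4}w$, $e'=N^{-1/4}e$, in which $z=(0,1)$. Since $|u'-u|\le C\sqrt e$, Definition 2.1(i) gives $\rho_e\le C(\mu-\lambda_{u'}+e\mu)$. So in the new variables $\theta',s'$, (3.2) reads
$$\varphi\le C+Cw'(N^{-1}+N^{-1/4}\theta'+s')^{3/4}(1\wedge Ns')^{1/32}.$$
Thus the new frames satisfy (3.2). In their limit, the fluctuations over duration $s$ are $O(s^{3/4})$ for every displacement.

Cut $[0,1]$ into $n$ slabs. By chaining, resampling one slab changes $M(0;z)$ by $O(n^{-3/4}\log^Cn)$ in $L^2$. By the Efron–Stein inequality, $M(0;z)$ is deterministic. The same holds for any two endpoints. Steps 1 and 2 now contradict $\varphi(z)\ge cw'$. ∎

**Lemma 3.4.** *A limit field with $\Lambda(v)=v^2$ and $M\le0$ almost surely is deterministic.*

*Proof.* Let $Y\ge0$ be the least cost in a fixed class of paths. Its survival function is log-concave. So either $Y=0$ almost surely, or
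$$\mathbb P(Y\le\varepsilon\mathbb EY)\le C\varepsilon,\qquad \mathbb EY^2\le C(\mathbb EY)^2.\tag{3.4}$$

**Step 1: vertical motion is free.** Let $Y$ be the least cost from $[0,1]\times\{0\}$ to $\mathbb R\times\{1\}$, and suppose that (3.4) holds. Let $q_i$ be the probability of a path of cost at most $N^{-1/20}$ from $[0,1]\times\{0\}$ to $[i,i+1]\times\{1\}$. By (3.3) and (3.4), $\sum_iq_i\le1/2$ for large $N$.

With high probability, the geodesic from $0$ to $(0,N)$ costs at most $N^{0.85}$ and stays in $|x|\le N$. So all but $N^{0.9}$ of its unit steps cost at most $N^{-1/20}$. The expected number of sequences of unit cells with this property is at most $N^{CN^{0.9}}2^{-N/2}\to0$. Hence $Y=0$.

Now subdivide the starting and ending sets repeatedly. At each stage some pair of intervals has an atom at cost zero, and so has cost zero almost surely. By continuity, $M(x,0;y,1)=0$ almost surely for some fixed $x,y$. Since $\mathbb EX\le0$, we have $x=y$. The same argument applies to every duration.

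**Step 2.** Let $Y(d,s)=-M(0,0;d,s)$, with mean $m(d,s)\ge d^2/s$. Since waiting is free, $Y(d,s)$ is the least cost of crossing a strip of width $|d|$ within a time window of length $s$. In particular, $m$ increases with $|d|$. We treat each sign of $d$ separately.

Put $\eta=10^{-3}$. A strip of width $d$ contains $k$ separated strips of width $d/2k$. Take $k$ large. By independence, (3.4) and a union bound over grids, the following holds with probability $1-O(s^{20})$:

> $(*)$ Within distance $s^{-40}$ of the origin, every crossing of a width $d\in[s^3,s^{-1}]$ in time at most $2s$ costs at least $s^\eta m(d/8k,4s)$.

Let $N=s^{-30}$. With high probability the geodesic from $0$ to $N(d,s)$ costs at most $2Nd^2/s$. It crosses at least $N/2$ strips of width $d$ in time at most $2s$ each. So $(*)$ gives
$$m(d,s)\le Cs^{-\eta}d^2/s\qquad(s^2\le|d|\le1).$$

Cut a fixed geodesic into pieces of duration $s$, with displacements $d_i$ and costs $y_i\ge0$. By $(*)$, $d_i^2/s\le Cs^{-\eta}y_i+s^3$. Resampling the $i$th slab lowers the total weight by at most an independent copy of $Y(d_i,s)$. By Efron–Stein and (3.4), the variance of the total weight is at most
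$$Cs^{-4\eta}\,\mathbb E\sum_iy_i^2+o(1).$$
This tends to zero, because $\sum y_i$ is the total cost and $\max y_i=O(s^{1/40})$. ∎

*Proof of Theorem 3.1.* **Step 1: positive weight.** Consider a limit of $A$-records. By Lemmas 3.3 and 3.4, $M(0;z)\ge\varepsilon$ has positive probability for some $z$ and $\varepsilon>0$. Concatenate $n$ such paths, and then return to $x=0$ in time $n^{1.1}$. By (3.3), the return costs $O(n^{0.9})$ with probability at least $1/2$.

Hence there are $R,\gamma>0$ and an integer $k_0$ with the following property. For every multiple $k$ of $k_0$, with probability at least $e^{-Ck}$, the box $[-R,R]\times[0,k]$ contains a path from $(0,0)$ to $(0,k)$ of weight at least $\gamma k$. We denote this event for a translate $B$ of the box by $E_B$.

**Step 2: growth.** We claim that, for large fixed $r$, the sequence cannot satisfy $w(e/r)\le r^{1/5}w(e)$.

Suppose it does. Put $S=r^{6/5}$ and $Y=M(0,0;0,S)$. By the definition of $w(e/r)$, $\operatorname{Var}Y\le Cr^{2/5}$. For the same reason, the geodesic stays within $r^{7/10}\log^Cr$ of the axis with high probability.

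Take $k\asymp\sqrt{\log r}$ and cut time into $n\asymp S/k$ blocks of duration $3k$. Let $d_i$ be the displacement of the geodesic in block $i$. Let $K_i$ be the constant in (3.3) for that block, with the origin moved to the unit cell where the geodesic enters.

With high probability, all $K_i\le\log^Cr$, and so $\sum|d_i|\le n\log^Cr$. Let $m=n/\log^{C'}r$ with $C'$ large. There are $e^{O(m\log\log r)}$ ways to specify $m$ blocks together with their entry cells. The probability that all of them have constant above $k^{1/100}$ is at most $e^{-mk^c}$. So at most $m$ blocks have $K_i>k^{1/100}$.

Summing (3.3) over the blocks now gives $\sum d_i^2/k\le Cnk^{0.85}$. Hence at least half of the blocks have $K_i\le k^{1/100}$ and $|d_i|\le k^{0.95}$.

Tile the middle third of each block by boxes $B$. In each of these good blocks, *select* the box nearest to the geodesic. A detour through a selected box costs $o(k)$.

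By Theorem A.2, we can condition on $E_B$ by decreasing edge weights in $B$. This never lowers $Y$, and it raises $Y$ by at least $1$ when $B$ is selected. So
$$\operatorname{Cov}(Y,\mathbf 1_{E_B})\ge\mathbb P(E_B)\,\mathbb P(B\text{ selected}).$$
The events $E_B$ are independent. By the inequalities of Bessel and Cauchy–Schwarz,
$$\operatorname{Var}Y\ge e^{-Ck}\sum_B\mathbb P(B\text{ selected})^2\ge r^{6/5-7/10-o(1)}.$$
This contradicts the upper bound and proves the claim.

**Step 3: item (i).** Step 2 applies to every sequence of 1-records tending to zero. So there is $r_0$ such that every small 1-record $e$ satisfies $w(e/r)\ge r^{1/5}w(e)$ for some $r\in[2^{14},r_0]$. The maximizer of $e'^{1/8}w(e')$ on $[e/r,e]$ is then a new 1-record, at which this function has at least doubled.

Small 1-records exist. Indeed, choose $e$ with $w(e)/e=n$. Theorem A.1(iii) gives $w(e)\ge n^{1/8-o(1)}$ along a subsequence, so $e^{1/8}w(e)$ is unbounded.

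Thus the 1-records tend to zero with bounded ratios. Item (i) follows from (3.1).

**Step 4: item (ii).** By a diagonal argument, the constants of Step 1 can be chosen uniformly over standard fields. Apply Step 1 at level $re$. In the original units, the path gains weight at rate $\gamma r$ and stays within $R/\sqrt r$ of the axis. Choose $r$ large, and such that $\tau$ is a whole number of blocks. ∎

## 4. Regularity, planting and coalescence

Fix a standard field $M$. Let $t_j$ be the time unit at level $4^je$, rounded down to a power of $2$. Put $\ell_j=2^jt_j$ and $w_j=4^jt_j$. Then
$$4\le t_j/t_{j+1}\le C,\qquad w_{j+i}\le C2^{-i/4}w_j.$$
In *$j$-units*, time, space and weight are measured in multiples of $t_j$, $\ell_j$ and $w_j$. In these units, (3.3) and Theorem 3.1(ii) hold with constants independent of $j\in\mathbb Z$.

A *$j$-slab* is a dyadic time interval $I$ of length $t_j$. We write $I^*$ for its union with its two neighbors.

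To *insert a strip* at an integer $x$ during $I$, keep the edges to the left of $x$, move those to the right by one unit, and fill the gap with fresh edges. The new environment has the original law.

### 4.1. Regularity

Work in $j$-units and fix an integer center $x$. Let $B_n=[x-2n,x+2n]\times I^*$.

Let $G_n^0$ be the event that (3.3) holds with $n^{1/100}$ in place of $K\log^C$, for endpoints within distance $n$ of $x$ and paths restricted to $B_n$. We require this also after inserting a strip at any integer in $[x-n,x+n]$. The fresh edges count as part of $B_n$.

Let $G_n$ be the event that $G_n^0$ holds and that, given the edges outside any one or two boxes with integer sides, its conditional failure probability is at most $n^{-2}/1000$.

The event $G_n$ depends only on $B_n$. By Markov's inequality, $\mathbb P(G_n^c)\le Ce^{-n^c}$.

The *index* of $(I,x)$ is the least $n$ such that $G_m$ holds for all $m\ge n$. The environment is *$n$-regular* if $G_m^0$ holds for all $m\ge n$. By construction:

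> **(R)** If the index is at most $n$, then after resampling one or two boxes the environment is $n$-regular with conditional probability at least $0.99$.

A function $h$ is *$k$-tame at $x$* if $|h(x+y)-h(x)|\le k(1+|y|)^{3/2}$ for $|y|\le1/\ell_j$, and the upper bound on $h(x+y)-h(x)$ holds for all $y$.

Suppose that $F$ and $g$ are $k$-tame profiles at the two ends of $I^*$, and that the environment is $k$-regular. The parabola then gives:

> **(S)** Among paths that meet $B_k$, the maximum of $F+\text{weight}+g$ is $F(x)+g(x)+O(k^C)$. This value is attained up to $O(k^C)$ by a path through any given point of $B_k$.

A *profile* below is the maximal weight from finitely many sources, or to a point, or to a horizontal line. We fix a small $\varepsilon_0>0$.

**Lemma 4.1.** *Let $\zeta$ be a point. Assume that $|\zeta|$, the constant $K$ in (3.3), and the inverse time from $\zeta$ to the point sources and point targets are all at most $j^C$.*

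*For $\sqrt j\le i\le j$, let $K_i$ be the index of the $i$-slab $I_i$ that contains $\zeta$. The center may be the position of $\zeta$, or any position at the start of $I_i^*$ between two optimal paths that end at $\zeta$.*

*Suppose that $K_i\le k2^{\varepsilon_0(j-i)}$ for these $i$, and that $j$ is large. Then all profiles at times in $I_j^*$ are $k^C$-tame at the center, and optimal paths through $\zeta$ stay within $k^C$ of it.*

*Proof.* Consider optimal paths with an endpoint within $(\ell_i,t_i/2)$ of $\zeta$. Let $V_i\ge1$ bound their displacement, in $i$-units, over the adjacent time $t_i/2$.

Compare such a piece with its subpiece at the next scale. The parabola and regularity bound the deviation from the chord by $C(K_i+V_i+V_{i-1})^{1/200}V_i^{4/5}$. The chord itself contributes $V_i/2$, because the unit of velocity doubles. By Young's inequality,
$$V_{i+1}\le\tfrac58V_i+\tfrac18V_{i-1}+CK_i.$$
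A path that reaches the terminal line sooner has displacement $O(K_i)$, by comparison with a path of zero displacement.

The initial values, at $i\approx\sqrt j$, are at most $2^{O(\sqrt j)}$ by (3.3). Hence $V_i\le Ck2^{\varepsilon_0(j-i)}$ for $i\ge j/2$.

Rerouting the adjacent piece shows that a profile oscillates by at most $(V_i+K_i)^Cw_i$ over distance $\ell_i$. Since $w_i/w_j\le\ell_i/\ell_j$, this gives tameness when $\varepsilon_0$ is small. At the coarser scales, the same recursion with the global bound (3.3) gives $V_i\le j^C$, which suffices. ∎

### 4.2. Planting a point reward

Work in $j$-units and fix a site $(x,s)$. Let $Q=[x-\varepsilon/2,x+\varepsilon/2]\times[s,s+\tau]$. A path *uses the site* if it stays within $\varepsilon$ of $x$ throughout $[s,s+\tau]$. Let $Z$ be the maximal weight of such a path over this time interval.

**Lemma 4.2.** *Fix $k,\varepsilon,m$ and $b>2m+1$. For small $\tau$ there are $p>0$ and an event of probability at least $0.999$, determined by the edges near but outside $Q$, on which resampling $Q$ has the following properties.*

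(i) *Let $F,g$ oscillate by at most $m$ on $[x-\varepsilon,x+\varepsilon]$. Let $h$ be the maximum of $F+\text{weight}+g-F(x)-g(x)$ over paths that use the site. Then the law of $h$ dominates $p$ times Lebesgue measure on $[2m+1,b]$.*

(ii) *Suppose the environment was $k$-regular before resampling, and that $Z\le2b$ afterward. Then a crossing of $[s,s+\tau]$ that meets $Q$ but does not use the site has weight at most $-c(\varepsilon^2+d^2)/\tau$, where $d$ is its displacement. This also holds for several sites at mutual distance at least $3\varepsilon$.*

*Proof.* (i) As $\tau\to0$, $Z\to0$ in probability. By Theorem 3.1(ii), $Z>b+2m$ has conditional probability at least some $p'>0$, whatever the outside is. Choose $b'$ large. For most outsides, we also have $\mathbb P(Z\le1)\ge1/2$ and $\mathbb P(Z>b'-2m)\le p'/2$.

The conditional distribution function $\Phi$ of $h$ is log-concave. It satisfies $\Phi(2m+1)\ge1/2$ and $\Phi(b')-\Phi(b)\ge p'/2$. Concavity of $\log\Phi$ gives $\Phi'\ge p'/4b'$ on $[2m+1,b]$.

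(ii) Split the path at its crossings between the distances $3\varepsilon/4$ and $\varepsilon$ from the site. A piece that meets $Q$ can be extended outside $Q$, at cost at most $2$, to a path that uses the site. So its weight is at most $2b+2$. Each such piece is adjacent to a crossing, which costs at least $c\varepsilon^2/\tau$. The other pieces avoid $Q$ and obey the original bounds. ∎

To *plant a reward $b$* means to resample $Q$ and obtain $Z\in[b,b+1]$. By the lemma, this has probability bounded below. Between tame profiles, it adds $b+O(k^C)$ to the best path that uses the site, and it creates no other competitive path.

### 4.3. Coalescence

**Lemma 4.3.** *For $R,\eta>0$ there is $\varepsilon>0$ such that, in every standard field, with probability at least $1-\eta$ the functions $M(x,0;\cdot,1)$, $|x|\le\varepsilon$, differ by constants on $[-R,R]$.*

*Proof.* **Step 1.** We first show that, for small $\varepsilon$, with probability at least $c$ the function $M(x,0;y,1)$ has the form $a(x)+a'(y)$ on $[-\varepsilon,\varepsilon]^2$.

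By the quadrangle inequality, this holds unless the leftmost geodesics from $(\pm\varepsilon,0)$ to $(\pm\varepsilon,1)$ are disjoint. Take $2n$ disjoint nearby translates of the interval. If $n$ of them fail, there are $n$ disjoint geodesics. Their weights are within $o(1)$ of $Y=M(0,0;0,1)$ as $\varepsilon\to0$.

We have $\mathbb P(Y\ge2)\ge c$ by Theorem 3.1(ii). We also have $\mathbb P(Y\ge1)\le1-c$, because $\mathbb EY\le0$ and $\mathbb EY^2\le C$. By the BK inequality, $n$ disjoint paths of weight above $3/2$ exist with probability at most $(1-c/2)^n$. So for large $n$, at least half of the translates succeed with probability at least $c/2$. Stationarity gives the claim.

**Step 2.** Let $g^\pm$ be the profiles toward $(\pm R,1)$. By monotonicity, it suffices to show that $g^+-g^-$ is constant near $(0,0)$.

Choose $n$ widely separated scales $t_{j_1}\gg t_{j_2}\gg\cdots$, and reveal the environment backward in time. By Lemma 4.1, for large $k$ both profiles are $k$-tame at $(0,t_{j_i})$ with probability at least $1-\eta/8$.

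On that event, plant a large reward on the axis in $[t_{j_{i+1}},t_{j_i}]$. Require regularity, and require the event of Step 1 for the time between $t_{j_{i+1}}$ and the site. This has conditional probability at least $p(k)>0$. It makes $g^+-g^-$ constant on $|x|\le c\ell_{j_i}$ at time $t_{j_{i+1}}$. With high probability, geodesics from near the origin are in this interval at that time.

So the failure probability is at most $\eta/4+(1-p)^{n/2}+o(1)$. ∎

## 5. Brownian invariance

**Theorem 5.1.** *Let $M$ be a standard field. Then $w_j^2\asymp\ell_j$ for $j\ge0$. There is $\varsigma\in(0,\infty)$ such that, if $g$ is an independent two-sided Brownian motion with variance $\varsigma^2$, then*
$$x\mapsto\sup_y\{M(x,0;y,t)+g(y)\}$$
*has the same increments in law as $g$.*

### 5.1. Near ties at the interface

Fix an integer horizon $N$ and finitely many sources at time $0$, with given heights. Split them at a gap into a left group and a right group. Let $f_s^-$ and $f_s^+$ be their profiles. Let $g_s$ be the profile toward the line at time $N$. Slabs and their neighborhoods $I^*$ are now cut off at the ends of $[0,N]$.

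Put $H^\pm=\sup f_N^\pm$ and $D=H^--H^+$. For $c\in\mathbb R$ let
$$F_s=\max(f_s^-,f_s^++c),\qquad H=\max(H^-,H^++c).$$
In this section $c$ denotes this offset, except in exponents of tail bounds.

The function $f_s^--f_s^+$ is nonincreasing. An interval on which it is constant persists for a positive time, so only countably many values occur on such intervals. Hence, for almost every $c$, the equation $f_s^-=f_s^++c$ has a unique solution $\phi_s$, continuous in $s$. We call $\phi$ the *interface*.

The *deficit* of a point $(y,s)$ is $H-F_s(y)-g_s(y)$. On the interface it is at least $|D-c|$.

Fix a large $J$ and work in $J$-units. A pair $(I,x)$, consisting of a $J$-slab and an integer, is *$r$-near* if both of the following hold:

- Some point of the interface during $I$ has deficit at most $r$.
- Some point of $[x,x+1]\times I$ has deficit at most $r$.

For $j\le J$, consider the $j$-slab $I_j\supset I$ with two centers: the interface at the start of $I_j^*$, and $x$. Both are rounded to $\ell_j\mathbb Z$. Let $K_j$ be the larger of the two indices, and set
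$$\kappa=\max_{\sqrt J/2\le j\le J}2^{-\varepsilon_0(J-j)}K_j.$$

We discard the event that the constant in (3.3), or some index within distance $e^J$ of the origin at a scale $j\le J$, exceeds $J^C$. It has probability $O(e^{-J^2})$ and contributes $o(1)$ below. On its complement, near pairs lie at distance at most $J^C$ from the origin and at times at least $J^{-C}$. So Lemma 4.1 applies, and the maximum defining $\kappa$ is attained at $j=J-O(\log J)$.

For a family of events indexed by $(c,I,x)$, define the normalized count
$$\mathcal N(\cdot)=w_J^{-1}\int dc\sum_{I,x}\mathbf 1\{\cdot\}.$$

**Proposition 5.2.** *For fixed $r,k,m$, the following hold uniformly in large $J$.*

(i) *The variables $\mathcal N(r\text{-near},\ \kappa\le k)$ are uniformly integrable.*

(ii) $\mathbb E\,\mathcal N(\kappa^m\text{-near},\ \kappa>k)\le C_me^{-k^c}$.

*Proof.* **Item (i).** Suppose that $(I,x)$ is $r$-near with $\kappa\le k$. Resample boxes around the two centers. By (R), the result is regular with probability bounded below.

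In one thin slab in the middle of $I^*$, plant two rewards. The first, $b_1$, is at $x$. The second, $b_2\gg b_1$, is to the left of the interface, at a bounded distance from it. Omit the first if $x$ is within a bounded distance of the interface. Given the edges outside the boxes, all this has probability at least $p=p(r,k)>0$.

For suitable $1\ll C_1\ll b_1\ll b_2$, depending on $r$ and $k$, statement (S) shows that the new environment has the following properties.

(a) $|D-c|\le C_1$, and the interface has deficit at most $C_1$ at the start of $I^*$.

(b) After $I^*$, its deficit always exceeds $C_1$. Indeed, a path of deficit at most $C_1$ must use the reward $b_2$. That site is left of the interface, whereas an optimal path from the right group to the interface stays on its right.

(c) Either $x$ is close to the interface, or every best path that avoids the neighborhood of the interface during $I^*$ passes close to $x$.

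Call this event a *decision* at $(c,I,x)$. By (b) and (c), for a given environment and a given $c$ there are $O(1)$ decisions. By (a), decisions occur only for $c$ in an interval of length $O(w_J)$. Therefore
$$\mathbb E\,\mathcal N(r\text{-near},\ \kappa\le k)\le p^{-1}\,\mathbb E\,\mathcal N(\text{decision})\le C(r,k).\tag{5.1}$$
We prove uniform integrability after item (ii).

**Item (ii).** Suppose that the maximum defining $\kappa$ is attained at scale $j$, with $K_j=n+1$ at one of the centers. Then $G_n$ fails there. By Lemma 4.1, the profiles at the ends of $I_j^*$ are $n^C$-tame at both centers.

Resample $B_n$. By (R) and (S), with conditional probability at least $1/2$, the parent pair at scale $j$ is $n^C$-near. The other center causes no difficulty: if it is far away its box is untouched, and otherwise it is covered by regularity at the first center.

The event that this conditional probability is at least $1/2$ depends only on edges outside $B_n$. It is therefore independent of $G_n$. (A center on the interface is determined by earlier times.) So the event under consideration has probability at most
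$$Ce^{-n^c}\,\mathbb P(\text{the parent pair is }n^C\text{-near}).$$

Each parent has at most $2^{C(J-j)}$ descendants. An $n^C$-near pair has a 1-near ancestor $O(\log n)$ scales above it. Put $a_J=\mathbb E\,\mathcal N(1\text{-near})$. Summing over $j$ and over $n+1>k2^{\varepsilon_0(J-j)}$ gives
$$\mathbb E\,\mathcal N(\kappa^m\text{-near},\ \kappa>k)\le C_me^{-k^c}\max_{i\le J}a_i.$$
Take $k$ large and use (5.1). We obtain $a_J\le C+\frac12\max_{i\le J}a_i$. Each $a_i$ is finite by (3.3), so the sequence is bounded. This proves (ii).

**Uniform integrability.** Let $\mathcal N_0=\mathcal N(r\text{-near},\ \kappa\le k)$. If $\mathcal N_0\ge n$, then a fixed fraction of its mass comes from triples that are preceded, before $I^*$, by mass at least $n/3-O(1)$. Triples within three slabs of each other are handled by first counting each $(c,I)$ once; this suffices below, where only one $x$ is used for each $(c,I)$. We therefore read item (i) with this convention.

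The modification in item (i) leaves earlier interfaces unchanged. It changes earlier deficits by a bounded amount. So on the corresponding decision events, $\mathcal N(r'\text{-near})\ge n/3-O(1)$ for some fixed $r'$. The proof of (5.1) now gives
$$\mathbb E[\mathcal N_0;\mathcal N_0\ge n]\le C\,\mathbb P\big(\mathcal N(r'\text{-near})\ge n/4\big)\le C/n.\qquad∎$$

Let $\mathcal C$ be the event that an optimal path from the left group meets an optimal path from the right group. On $\mathcal C$, the losing path must cross the interface, and it does so at a point of deficit at most $|D-c|$. Hence
$$w_J^{-1}\int dc\,\#\{I:\ (I,x)\text{ is 1-near for some }x\}\ge2\quad\text{on }\mathcal C.\tag{5.2}$$

### 5.2. Inserting a strip

Let $U(v,c)=\mathbb EH$, where $v$ is the gap between the two groups.

**Proposition 5.3.** *There are uniformly integrable variables $A_J$ such that, for $\psi\in C_c(\mathbb R)$,*
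$$\int\psi(c)\,[U(v+\ell_J,c)-U(v,c)]\,dc=w_J^2\big(\mathbb E[A_J\psi(D)]+o(1)\big).\tag{5.3}$$
*Moreover, $A_J\to0$ in probability off $\mathcal C$. If $\mathbb P(\mathcal C)>0$, then no weak limit of $A_J$ is zero.*

*Proof.* **The identity.** Work in $J$-units. Let $\Gamma F_s$ be obtained from $F_s$ by moving the part to the right of $\phi_s$ by one unit, with value $-\infty$ in the gap.

For a slab $I=[s,s']$, let $\widetilde M$ be the field with a strip inserted at the integer nearest to $\phi_s$. Define
$$P_1(y)=\sup_x\{\Gamma F_s(x)+\widetilde M(x,s;y,s')\},\qquad P_2=\Gamma F_{s'},$$
$$\epsilon_I=\sup(P_1+g_{s'})-\sup(P_2+g_{s'}).$$
Given the past, $\widetilde M$ has the law of $M$. So
$$\mathbb E\epsilon_I=\mathbb E\sup(\Gamma F_s+g_s)-\mathbb E\sup(\Gamma F_{s'}+g_{s'}).$$
This telescopes. At time $0$, $\Gamma$ widens the gap. At time $N$, it does not change the supremum. In the original units, set
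$$A_J=w_J^{-2}\int dc\sum_I\epsilon_I .$$

Let $x$ be the cell of an optimal path at time $s'$, and let $\kappa$ be as in Section 5.1. By tameness, $P_1=P_2$ at distances greater than $\kappa^C$ from $\phi_s$, because optimal paths to such points avoid the cut. Within that distance, both $P_i+g_{s'}$ have maximum $F_s(\phi_s)+g_{s'}(\phi_s)+O(\kappa^C)$. Hence $|\epsilon_I|\le\kappa^C$.

If $\epsilon_I\ne0$, this local maximum is within $\kappa^C$ of $\sup(P_2+g_{s'})$. By tameness at $x$, that supremum is at least $H-\kappa^C$. So $(I,x)$ is $\kappa^C$-near.

Proposition 5.2 now gives uniform integrability. Since only offsets $c=D+o(1)$ contribute, (5.3) follows. Off $\mathcal C$, compactness shows that deficits on the interface are bounded away from zero, so $A_J\to0$.

**Nondegeneracy.** We use a second coupling. Cut time into very short intervals, and insert a unit strip at the position of the interface at the start of each. These positions are adapted, so the result is again an i.i.d. environment. Let $\widetilde H$ be its optimal value for the gap $v+\ell_J$.

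For almost every $c$, the winning path stays at positive distance from the interface. For a fine enough mesh it survives the insertion, shifted if it comes from the right. So $\widetilde H\ge H$ with probability tending to one as the mesh goes to zero.

Now consider a decision. It has conditional probability at least $p$ given the edges outside the boxes. The winning path crosses $I^*$ near the interface with bounded weight. After removing events of conditional probability at most $p/2$, we may assume two more things:

- The interface moves by less than $1/4$ during a fixed short time inside $I^*$, before the rewards.
- The new environment satisfies the lower bounds of (3.3) near the interface, with some fixed constant.

By the first property, the strip contains a fixed small box of fresh edges. By Theorem 3.1(ii) and Harris's inequality in the fresh edges, with probability bounded below the second property holds and this box contains a path of any prescribed weight. A detour through the box gives $\widetilde H\ge H+w_J$.

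There are $O(1)$ decisions for each $c$. By (5.1), (5.2) and Proposition 5.2(ii), $\mathbb E\,\mathcal N(\text{decision})$ is bounded below when $k$ is large. So for $\psi\ge0$ equal to $1$ on a large interval, the left side of (5.3) is at least a positive constant times $w_J^2$. ∎

### 5.3. The coefficient is constant

**Proposition 5.4.** *Every subsequence has a further subsequence along which $A_J\to\alpha\mathbf 1_{\mathcal C}$ weakly in $L^1$. The constant $\alpha>0$ is the same for all sources and all horizons.*

*Proof.* Let $A$ and $A'$ be weak limits along a common subsequence, for two choices of data that may be equal. Suppose that, for some $\beta<\beta'$, both events
$$\mathcal E=\mathcal C\cap\{A<\beta\},\qquad\mathcal E'=\mathcal C'\cap\{A'>\beta'\}$$
have positive probability. We derive a contradiction. Together with the Dunford–Pettis theorem and Proposition 5.3, this proves the proposition.

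Fix a large $j$ and work in $j$-units. The limit $J\to\infty$ is taken afterward.

**Step 1: a reference configuration.** Consider two sources $y_\pm=(\pm d,0)$ and the target $z=(0,1)$. Use (3.3), Lemma 4.3 and its time reversal to choose, in this order, $R$, $d$, $\vartheta$ and $\varepsilon$ such that the following hold with probability at least $0.99$.

(a) Paths from the $\varepsilon$-neighborhood of $y_\pm$ to that of $z$ that are close enough to optimal stay inside $(-R,R)$. Up to time $\vartheta$ they stay within $d/2$ of $y_\pm$.

(b) At time $1/2$, the profiles from $y_-$ and $y_+$ differ by a constant on $[-R,R]$.

(c) Moving $y_\pm$ by at most $\varepsilon$ changes its profile at time $\vartheta$ by a constant on $[-R,R]$. The same holds for $z$ at time $1/2$.

In a regular environment these statements depend only on a fixed bounded box. We call its edges, including those used for strips, the *inner environment*.

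**Step 2: planting it.** By (5.2) and Proposition 5.2(ii), there is $k$ such that the pairs $(c,I)$ that are 1-near with $\kappa\le k$ have expected normalized count at least $\mathbb P(\mathcal E)$ on $\mathcal E$. The count is taken at scale $j$. It remains at least $\mathbb P(\mathcal E)/2$ on any large enough subset $\mathcal E_0\subset\mathcal E$.

For such a pair, round the position of the interface at the start of $I^*$ to a dyadic grid much finer than $d$. Call the result the origin. We may assume that the interface is within $d/4$ of the origin for all offsets within some $\eta_0>0$ of $c$. This loses an arbitrarily small fraction of the count.

Resample the box around the origin. Reserve a thin slab at its start, a unit of time for the inner environment, and then a second thin slab. With conditional probability at least $0.9$, the result is regular, satisfies (a)–(c), and lies in the events of Lemma 4.2 at $y_\pm$ and $z$.

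Plant a large reward at $z$, and then one at $y_+$. Finally resample the box at $y_-$. Let $h^\pm$ be the best total weight of a path that uses $y_\pm$. The value $h^+$ does not depend on the box at $y_-$. So by Lemma 4.2(i), $|h^--h^+|\le\eta$ has conditional probability at least $p\eta$. For $\eta\ll\eta_0$, this event implies $D-c=h^--h^+$.

Integrate these events over $c$, sum over $I$, and divide by $\eta w_j$. The result is a random variable $h\ge0$ with three properties.

- It is bounded by an absolute constant. Indeed $|c-D|\le\eta w_j$, and $I^*$ must contain the time at which the two optimal paths merge.
- Under the measure $h\,d\mathbb P$, the inner environment has density at least $\delta q$ with respect to its own law. Here $0\le q\le1$, $\mathbb Eq\ge0.9$, and $\delta>0$ does not depend on $j$ or $\mathcal E_0$.
- Every configuration with $h>0$ agrees, outside a time interval of length $3t_j$, with a configuration in $\mathcal E_0$.

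The event $\mathcal E$ is measurable with respect to countably many continuous fields, namely $M$ and the fields $\widetilde M$. Choose $\mathcal E_0$ compact in their product space, with the constant in (3.3) bounded for each field. Choose an open set $\mathcal O\supset\mathcal E$ of nearly the same probability.

Two fields that satisfy (3.3) and agree outside a thin time slab are uniformly close. So $\mathbb E[h;\mathcal O^c]\to0$ as $j\to\infty$. Thus $\mathbb E[h;\mathcal E^c]$ can be made arbitrarily small while $\delta$ stays fixed.

**Step 3: coupling.** Construct $h'$ from $\mathcal E'$ in the same way. Since $\mathbb E(q\wedge q')\ge0.8$, we can decrease $h$ and $h'$ so that they induce the same measure on the inner environment, of mass at least some fixed $\delta'>0$. Couple the two configurations so that their inner environments coincide.

In each configuration, all nearly optimal paths use $z$ and one of $y_\pm$. By (a) and (b), for $c$ near $D$ the interface has small deficit only in $(-R,R)\times[\vartheta,1/2]$. By (c), at nearly optimal points of this region the profiles $F$ and $g$ agree, up to constants, with those of the reference configuration at offset $c-D$ from its tie. The interface agrees there too.

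For large $J$, the terms $\epsilon_I$ depend only on these data and on the inner environment. The dyadic grids are also aligned. So $A_J-A_J'\to0$ in probability under the coupling.

By uniform integrability, $\mathbb E[Ah]=\mathbb E[A'h']$. But $h$ and $h'$ are bounded, have equal mass at least $\delta'$, and are concentrated on $\mathcal E$ and $\mathcal E'$ up to arbitrarily small errors. This is the contradiction. ∎

*Proof of Theorem 5.1.* Integrate (5.3) over $v$ in a compact interval and divide by $\ell_J$. The bounds above are uniform on such intervals. The left side converges, and $\mathbb P(\mathcal C)>0$ for small gaps by Lemma 4.3. So $2\alpha w_J^2/\ell_J$ converges to some $\varsigma^2<\infty$, and in the sense of distributions,
$$\partial_vU\,dc=\tfrac12\varsigma^2\,\mathbb P(D\in dc,\ \mathcal C),\qquad\partial_c^2U\,dc=\mathbb P(D\in dc).\tag{5.4}$$

If $\varsigma=0$, then (5.4) for two single sources shows that $g_0$ is constant. Planting a reward near one source shows that it is not. So $\varsigma>0$. Since the subsequence was arbitrary, $w_j^2\asymp\ell_j$.

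For two single sources, (5.4) gives
$$\mathbb E(g_0(v)-g_0(0))^2\le\varsigma^2v,\qquad\mathbb E(g_0(v)-g_0(0))^4\le3\varsigma^4v^2.$$
So $g_0-g_0(0)$ is tight as $N\to\infty$, with at most linear growth. By Lemma 4.3 at large scales, $\mathbb P(\mathcal C)\to1$.

Let $W$ be a limit point. By (5.4), the function $\mathbb E\max_i(c_i+W(x_i))$ solves the heat equation in each gap and the corresponding offset. When a gap closes, two sources merge into one. By induction on the number of sources, and by uniqueness for the heat equation under linear growth, this function is the same as for Brownian motion with variance $\varsigma^2$.

Its derivative in $c_1$ is the joint distribution function of the differences $W(x_i)-W(x_1)$. So $W$ is that Brownian motion. Invariance follows by letting $N\to\infty$ in the identity $g_0(x)=\sup_y\{M(x,0;y,t)+g_t(y)\}$. ∎

## 6. Identification of the limit

Rescale weight and space, keeping time and the parabola fixed, so that $\varsigma^2=2$.

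**Theorem 6.1.** *After this rescaling, $M$ is the directed landscape.*

### 6.1. The hitting kernel

For $a,b>0$, let $\nu_{ab}$ be the following infinite measure on functions $g$. The value $g(0)$ has density $e^{-(a+b)g(0)}$. The increments are Brownian with variance $2$, with slope $2a$ on the left and slope $-2b$ on the right.

Let $\mathcal W$ be Wiener measure with Lebesgue-distributed height. On any interval $[-L,L]$, $\nu_{ab}$ is a constant multiple of $e^{-ag(-L)-bg(L)}\mathcal W$.

Say that $g$ *hits* $f$ if $\sup(f+g)>0$, and put
$$\mathcal K^f(a,b)=\nu_{ab}(g\text{ hits }f).$$

Let $\tau$ be small and let $L=\log^{C_0}(1/\tau)$, with $C_0$ large. Put $\eta=\tau^{1/3}L^C$ and $\delta=\tau^{2/3}L^C$. We discard events of probability $O(e^{-L^2})$. Even after weighting by densities of $L^2$ norm $e^{O(L)}$, they contribute less than any power of $\tau$.

Let $f$ be a profile that is bounded above by a fixed downward parabola and is $L^C$-tame on $[-3L,3L]$ at time scale $\tau$. Put
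$$f'(y)=\sup_x\{f(x)+M(x,0;y,\tau)\}.$$
Since $w_j\asymp t_j^{1/3}$, we have $|f'-f|\le\eta$ on $[-2L,2L]$. Also, $f'(y)$ depends only on the data within distance $\delta$ of $y$. The same statements hold for the backward evolution $g'$ of a Brownian profile $g$. Up to negligible errors, we may restrict hits to $|x|\le L$ and heights to $|g(0)|\le L$.

**Lemma 6.2.** $\mathbb E\,\mathcal K^{f'}(a,b)=e^{\tau(a^3+b^3)/3}\,\mathcal K^f(a,b)+O(\tau^{5/4})$.

*Proof.* Put $Y=g'-g$. Write $\mathbb E_\xi$ for expectation when $g$ has slope $2\xi$.

Let $\Psi$ be a bounded function of the increments on $[-L,L]$. By Theorem 5.1 and the Cameron–Martin formula,
$$\mathbb E_\xi\Psi(g)=\mathbb E_\xi\big[\Psi(g')\,e^{\xi(Y(2L)-Y(-2L))}\big].$$
The two factors are independent up to negligible errors. Taking $\Psi=1$ shows that the second has mean one. Summing over $O(1/\tau)$ steps shows that Brownian motion with any slope is invariant. Its mean growth is then linear in time, and (3.3) identifies the rate:
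$$\mathbb E_\xi Y(x)=\xi^2\tau.\tag{6.1}$$

Let $\bar g_\pm$ be the averages of $g$ over $\pm[2L,2L+1]$. Let $\nu'$ be the multiple of $e^{-a\bar g_--b\bar g_+}\mathcal W$ that agrees with $\nu_{ab}$ on $[-2L,2L]$. Since $\mathcal W$ is invariant, up to negligible errors,
$$\mathcal K^f(a,b)=\int\nu'(dg)\,\mathbb E\big[\mathbf 1\{g'\text{ hits }f\}\,e^{-a\bar Y_-}e^{-b\bar Y_+}\big].$$
The three factors are again independent. Moreover, $g'$ hits $f$ exactly when $g$ hits $f'$.

Under $\nu'$, the slope on $[2L,2L+1]$ varies linearly from $-2b$ to $0$. Freezing the slope on a window of length $\delta$ changes $g$ by $O(\delta^2)$. So (6.1) gives $\mathbb E\bar Y_+=\tau b^2/3+O(\delta^2)$. By locality, $\operatorname{Var}\bar Y_+=O(\eta^2\delta)$. Hence
$$\mathbb Ee^{-b\bar Y_+}=e^{-\tau b^3/3}+O(\tau^{5/4}).$$
The left end is treated in the same way. ∎

**Lemma 6.3.** *With $\mathcal K=\mathcal K^{f'}$,*
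$$\operatorname{Cov}\big(\mathcal K(a,b),\mathcal K(a',b')\big)-\operatorname{Cov}\big(\mathcal K(a,b'),\mathcal K(a',b)\big)=O(\eta^4).$$

*Proof.* Divide the slab into independent blocks of width $\delta$. Let $\omega^{(i)}$ be the environment with block $i$ resampled. Let $\omega^{[i]}$ have the first $i$ blocks resampled. We use the covariance identity [Ch1]
$$\operatorname{Cov}(V,V')=\tfrac12\sum_i\mathbb E\big[(V(\omega)-V(\omega^{(i)}))\,(V'(\omega^{[i-1]})-V'(\omega^{[i]}))\big].$$

Fix $i$. The first difference compares profiles $f_1,f_2$ that agree outside a window $[x,x']$ of length $O(\delta)$. By the Markov property,
$$(\mathcal K^{f_1}-\mathcal K^{f_2})(a,b)=\iint\alpha_a(z)\,\pi(z,z')\,\beta_b(z')\,dz\,dz'.$$
Here $\pi$ is a difference of killed heat kernels across the window, and it does not depend on $a$ or $b$. The left factor is
$$\alpha_a(z)=e^{-a^2L}\,\mathbb E\big[e^{-ag(-L)};\ \text{no hit on }[-L,x]\ \big|\ g(x)=z\big].$$
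The right factor $\beta_b$ is analogous. Up to negligible errors, we may restrict $z$ and $z'$ to $-f(x)+O(\eta)$. The second difference has the same form, with $\tilde\alpha,\tilde\pi,\tilde\beta$.

Up to a constant, $\alpha_{a'}(z)/\alpha_a(z)$ is the mean of $e^{(a-a')g(-L)}$ for a Brownian motion with drift, started at $z$ and conditioned to stay below $-f_1$. This conditioned process is monotone in its starting point and in its barrier [CH]. It also commutes with vertical shifts. All the starting points and barriers involved differ by $O(\eta)$. So the ratio varies by a factor $e^{O(\eta)}$, that is,
$$|\alpha_a\tilde\alpha_{a'}-\alpha_{a'}\tilde\alpha_a|\le C\eta\,\alpha_a\tilde\alpha_{a'}.$$
The same holds for $\beta$.

Write each covariance in both orders. The integrand for twice the expression in the lemma then factors as
$$(\alpha_a\tilde\alpha_{a'}-\alpha_{a'}\tilde\alpha_a)\,\pi\tilde\pi\,(\beta_b\tilde\beta_{b'}-\beta_{b'}\tilde\beta_b).$$
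So the expression is at most $C\eta^2\sum_i\mathbb E[m_i\tilde m_i]$. Here $m_i$ is the $\nu_{ab}$-mass of the functions that hit exactly one of $f_1,f_2$, and $\tilde m_i$ is defined likewise.

All such functions satisfy $|\sup(f+g)|\le\eta$. Integrating over the height shows that this set has mass $O(\eta)$. Hence $\tilde m_i\le C\eta$.

By exchangeability, $\mathbb Em_i$ is twice the expected mass of the functions that hit $f_1=f'$ and miss $f_2$. These functions hit $f'$ only inside the $i$th window, so the sets have bounded overlap as $i$ varies. Hence $\sum_i\mathbb Em_i\le C\eta$. ∎

### 6.2. Proof of Theorem 6.1

Fix $y_1<\dots<y_m$ and $r_1,\dots,r_m$. Let $\mathcal P_t(f)$ be the probability that the KPZ fixed point started from $f$ is at most $r_i$ at $(y_i,t)$ for all $i$.

Let $f_0$ be upper semicontinuous and equal to $-\infty$ outside a compact set. Let $f_s$ be its evolution under $M$. We claim that, for an absolute constant $c_0>0$,
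$$\mathbb E\,\mathcal P_t(f_{s_0})=\mathcal P_{t+s_0}(f_0)\qquad\text{whenever }s_0\le c_0t.\tag{6.2}$$

**Step 1: minors.** Run $f_s$ in steps of length $\tau$ from a time $s_1>0$ to $s_0$. Stop when the bound
$$f_s(x)\le R-(|x|-R)_+^2/2s_0\tag{6.3}$$
first fails. If a step falls in a discarded event, keep the previous value and stop. By Lemma 4.1, failure of tameness is such an event.

Let $\bar s$ be the stopping time. We work on the event that (6.3) holds at time $s_1$. The stopped profile satisfies (6.3) with $R+1$ and $4s_0$ in place of $R$ and $2s_0$.

For fixed $a_i,b_j>0$, consider the matrix
$$Z_s=\big[e^{-s(a_i^3+b_j^3)/3}\,\mathcal K^{f_s}(a_i,b_j)\big]_{i,j\le n}.$$
It is bounded, and its increments $\Delta Z$ are $O(\eta)$. By Lemma 6.2, they have conditional mean $O(\tau^{5/4})$. Therefore $\sum\mathbb E|\Delta Z|^2\le C$. By Lemma 6.3, the $2\times2$ minors of $\Delta Z$ have conditional mean $O(\tau^{5/4})$.

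Expand $\det(Z+\Delta Z)$ in minors of $\Delta Z$ and sum over the steps. The minors of order at least three contribute $O(\eta)\sum\mathbb E|\Delta Z|^2$. Hence
$$\mathbb E[\det Z_{\bar s}-\det Z_{s_1}]\to0\qquad(\tau\to0).\tag{6.4}$$

**Step 2: complex parameters.** Formula (A.1) extends $\mathcal K^f$ analytically. Assume (6.3), with the relaxed constants, and let $\operatorname{Re}b\ge1\vee|b|/3$.

Tilt the Brownian motion in $E^+_b$ to have drift $2\operatorname{Re}b$. This gives
$$|E_b^+(v)|\le e^{v\operatorname{Re}b}\,\mathbb E\big[e^{|b|^2\rho};\ \rho<\infty\big].$$
For $x\ge C_R+C\sqrt{s_0v_-}$, a hit in $[x,x+1]$ has probability at most $Ce^{-cx^3/s_0^2}$. For $v\ge C_R$, any hit has probability at most $Ce^{-cv^{3/2}/\sqrt{s_0}}$. The same bounds hold for $E_a^-$. Integrating over $v$, we obtain
$$|\mathcal K^f(a,b)|\le\exp\big(Cs_0(|a|^3+|b|^3)+C_R(|a|^2+|b|^2)\big),\tag{6.5}$$
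where $C$ is absolute. By Vitali's theorem, (6.4) extends to these complex parameters.

**Step 3: the Fredholm series.** Apply Theorem A.3 to $\mathcal P_{t+s_0-s}(f_s)$. Each term of the series is a finite sum of integrals of minors of $Z_s$, against weights that do not depend on $s$.

If $s_0\le c_0t$, the cubic decay along the contours dominates (6.5). Conjugate the $(i,j)$ entry of the kernel by $e^{iz-jz'}$, where $i,j$ are the indices of the points. All entries are then at most $C_Re^{-z}$. Hadamard's inequality bounds the $n$th term by $C_R^nn^{n/2}/n!$.

By dominated convergence,
$$\mathbb E\big[\mathcal P_{t+s_0-\bar s}(f_{\bar s})-\mathcal P_{t+s_0-s_1}(f_{s_1})\big]\to0 .$$
Let $R\to\infty$. By (3.3), the probability of stopping early tends to zero. Then let $s_1\to0$, using (3.3) and the variational formula for $\mathcal P$. This proves (6.2).

**Step 4.** By monotone approximation, (6.2) holds for every upper semicontinuous $f_0$ that is bounded above. It can therefore be iterated, which removes the restriction $s_0\le c_0t$.

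Let $t\to0$. We find that $f_{s_0}$ has the law of the KPZ fixed point at time $s_0$. The evolution under $M$ has independent increments, is monotone, and commutes with adding constants. Theorem A.4 completes the proof. ∎

### 6.3. Proofs of the main theorems

*Proof of Theorem 2.2.* By (3.1), we can choose $e=e_n$ with $w(e)/e=n$. By Theorems 3.1 and 6.1, along any ultrafilter the frames converge to $a\mathcal L(x/\sqrt a,s;y/\sqrt a,t)$ for some $a\in(0,\infty)$.

By (3.2), the moments converge, so $\sigma_n/w(e_n)\to a$. Hence $\mathcal L_n$ converges to $\mathcal L$ along every ultrafilter. The convergence is uniform on compact sets by Lemma 3.2. This proves (ii) and (iii).

Convergence of the variance of $\mathcal L_n(0,0;0,r)$, together with the scale invariance of $\mathcal L$, gives (i). ∎

*Proof of Theorem 2.3.* Consider a geodesic from $(x,0)$, with $|x|\le R$, to $(\xi t,t)$. Let $v_i$ be its mean velocity up to its first visit to time $2^i$.

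Definition 2.1(i) and the bound (3.3) before the limit give $|v_i-v_{i+1}|\le K^C2^{-i/20}$ for large $i$. This follows by downward induction on $i$, uniformly in $t$ and in large $n$. So with probability tending to one as $N=2^i\to\infty$, all these geodesics reach time $N$ within $N^{0.96}$ of $\xi N$.

On this event, up to $o(1)$, both the $\limsup$ and the $\liminf$ defining $B_n^\xi(x)$ lie between the extreme values of
$$\mathcal L_n(x,0;y,N)-\mathcal L_n(0,0;y,N),\qquad|y-\xi N|\le N^{0.96}.$$
Let $n\to\infty$ using Theorem 2.2. Then let $N\to\infty$ using Theorem A.5. ∎

## 7. Open problems

(i) Show that every direction is curved in the sense of Definition 2.1.

(ii) Show that $\sigma_n/n^{1/3}$ converges. This calls for a rate in Proposition 5.4.

(iii) Remove log-concavity. Apart from giving exponential tails and excluding atoms, it is used only in Lemmas 3.3, 3.4 and 4.2.

(iv) Upgrade Theorem 2.3 to convergence in the Skorokhod space $D(\mathbb R,C(\mathbb R))$.

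## Appendix A. Results from the literature

**Theorem A.1.** *Let the edge weights be continuous with a finite exponential moment.*

(i) [Ke2, Al] *We have $\mathbb P(|T(0,z)-\mathbb ET(0,z)|\ge r\sqrt{|z|})\le Ce^{-cr}$ for $r\le c|z|$. Also $0\le\mathbb ET(0,z)-\mu(z)\le C\sqrt{|z|}\log|z|$ for lattice points with $|z|\ge2$.*

(ii) [Ke1] *With probability at least $1-Ce^{-cm}$, every self-avoiding path from $0$ with at least $m$ edges has passage time at least $cm$.*

(iii) [NP] *Suppose the limit shape lies in a disk whose boundary passes through its boundary point $u$. Then for every $\varepsilon>0$, $\operatorname{Var}T(0,nu)\ge n^{1/4-\varepsilon}$ for infinitely many $n$.*

**Theorem A.2.** *The following hold for product measures.*

(i) (Harris, Strassen) *Increasing events are positively correlated. The law conditioned on an increasing event can be coupled above the original law.*

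(ii) (van den Berg–Kesten) *A monotone event of probability $p$ occurs $n$ times disjointly with probability at most $p^n$.*

(iii) [Pr] *Suppose the edge law is log-concave. Let $Y$ be a minimum of passage times plus constants over a fixed class of paths. Then $r\mapsto\mathbb P(Y\ge r)$ is log-concave, also conditionally on any set of edges.*

Item (iii) holds because $\{Y\ge r\}$ is jointly convex in the weights and $r$.

For the next theorem, let $B$ be Brownian motion with variance $2$, started at $v$. Let $\rho$ be the first $x\ge0$ with $B(x)\le f(\pm x)$. Put $E_a^\pm(v)=\mathbb E_v[e^{aB(\rho)-a^2\rho};\rho<\infty]$. By the Cameron–Martin formula,
$$\mathcal K^f(a,b)=\int\big[E_a^-(v)e^{bv}+e^{av}E_b^+(v)-E_a^-(v)E_b^+(v)\big]\,dv.\tag{A.1}$$

**Theorem A.3** ([MQR]; see [QR, Section 1.1]). *We have $\mathcal P_t(f)=\det(I-\mathbf K)$ on $\bigoplus_iL^2(r_i,\infty)$, where*
$$\mathbf K_{ij}(z,z')=-e^{(y_j-y_i)\partial^2}(z,z')\mathbf 1_{i<j}+\iint\frac{da\,db}{(2\pi\mathrm i)^2}\,\mathcal K^f(a,b)\,e^{t(a^3+b^3)/3-y_ia^2+y_jb^2-az-bz'}.$$
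*The contours are the rays from $m+1$ at angles $\pm\pi/3$. The KPZ fixed point has the law of $\sup_x\{f(x)+\mathcal L(x,0;\cdot,t)\}$* [NQR2].

This is the published kernel, with each Airy factor written as a contour integral. We use it only when (6.5) justifies exchanging the integrals.

**Theorem A.4** ([DZ, Theorem 1.2]). *Consider random operators indexed by rational times $s\le t$, acting on finite rational combinations of narrow wedges. Suppose they have KPZ fixed point marginals and independent increments, are monotone under composition, and commute with adding constants. Then they are given by the variational formula for a directed landscape.*

**Theorem A.5** ([BSS, Theorems 5.1, 5.3 and 5.5]). *Fix $\xi$ and a compact set of values of $x$. Almost surely, whenever $y_t/t\to\xi$,*
$$\mathcal L(x,0;y_t,t)-\mathcal L(0,0;y_t,t)=W_\xi(x,0;0,0)$$
*for all large $t$, where $W$ is the Busemann process of $\mathcal L$. The family $\{W_{\xi+}(\cdot,0;0,0)\}_\xi$ is the stationary horizon.*
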